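\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{setting}[thm]{Setting}
\numberwithin{equation}{thm}
\newcommand{\fkm}{\mathfrak m}
\newcommand{\fkc}{\mathfrak c}
\newcommand{\calK}{\mathcal K}
\newcommand{\calH}{\mathcal H}
\newcommand{\calO}{\mathcal O}
\newcommand{\Der}{\operatorname{Der}}

\title[The proportion of non-Weierstrass semigroups]{Canonical ideals and the proportion of non-Weierstrass numerical semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a positive proportion of the numerical semigroups of large genus are not Weierstrass semigroups, in any characteristic. This gives a negative answer to the question of whether almost every numerical semigroup is Weierstrass. In characteristic zero the corresponding monomial curves are not even smoothable. The obstruction is a system of linear equations indexed by the exponents of the fractional canonical ideal.
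\end{abstract}

\maketitle

{\footnotesize \tableofcontents}

\section{Introduction}

This paper studies how often a numerical semigroup fails to be the Weierstrass semigroup of a point on a smooth curve. Hurwitz \cite{Hu} asked whether such a failure ever occurs, and R.-O. Buchweitz \cite{B1} found the first examples. Further families are due to F. Torres \cite{T}, J. Komeda \cite{Ko}, and D. Eisenbud and F.-O. Schreyer \cite{ES}. In the positive direction, Eisenbud and J. Harris \cite{EH} realized the primitive semigroups of small weight, and N. Pflueger \cite{Pf} extended their result to semigroups of small effective weight. Komeda \cite{Ko} raised the problem of counting by genus, which was taken up by N. Kaplan and L. Ye \cite{KY}; see \cite{Ka} for a survey.

We first fix some terminology. Let $H\subseteq\mathbb N$ be a numerical semigroup. The elements of $\Lambda=\mathbb N\setminus H$ are its gaps, their number $g$ is its genus, and the largest gap $F$ is its Frobenius number. Let $n_g$ be the number of numerical semigroups of genus $g$, and let $\varphi=(1+\sqrt5)/2$. By a theorem of A. Zhai \cite{Z}, $n_g\varphi^{-g}$ has a finite positive limit.

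\begin{definition}
We say that $H$ is \emph{Weierstrass over a field $k$} if there are a smooth projective geometrically connected curve $C$ over $k$ and a point $P\in C(k)$ such that $H$ is the set of pole orders at $P$ of the nonzero regular functions on $C\setminus\{P\}$.
\end{definition}

Buchweitz's test says that, for a Weierstrass semigroup with $g\ge2$, the $q$-fold sumset of $\Lambda$ has at most $(2q-1)(g-1)$ elements for every $q\ge2$. The following theorem shows that neither this test nor the existence theorem of \cite{EH} says anything about a typical semigroup.

\begin{thm}[\cite{KY}]
Among the numerical semigroups of genus $g$, the proportion of those which fail Buchweitz's test tends to $0$ as $g\to\infty$. So does the proportion of those realized by the theorem of Eisenbud and Harris.
\end{thm}

It has therefore remained open whether almost every numerical semigroup is Weierstrass. To our knowledge, no positive lower bound was known for the proportion of the exceptions. Our main result supplies one.

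\begin{thm}\label{main}
There is a constant $c>0$ such that, for all large $g$, at least $c\,n_g$ numerical semigroups $H$ of genus $g$ have the following properties.
\begin{enumerate}[{\rm (1)}]
\item $H$ is not Weierstrass over any field.
\item $k[[H]]$ is not smoothable, for every algebraically closed field $k$ of characteristic zero.
\end{enumerate}
\end{thm}

We do not determine the limiting proportion of Weierstrass semigroups. We expect it to be $0$, but our constant $c$ is very small, and Example \ref{elliptic} shows where the method stops.

Our obstruction is phrased in terms of the canonical ideal, which also appears in the work of T. D. M. Chau, S. Goto, S. Kumashiro, and N. Matsuoka \cite{CGKM}. For a one-dimensional Cohen--Macaulay local ring $(R,\fkm)$, they place the canonical module as a fractional ideal $R\subseteq K\subseteq\overline R$. They then read off the structure of $R$ from the products $\fkm K$, $K^2$, and $S=R[K]$ by duality with respect to $K$. Their subject is the case where these products are almost as small as possible. Our semigroups lie at the opposite extreme, where $\fkm K$ and $S$ are as large as possible. For $R=k[[H]]$, the exponents of $K$ form the set
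$$\calK=\{x\in\mathbb Z\mid F-x\notin H\}.$$
Each element of $\calK$ will give linear equations on the Laurent coefficients of the functions on a curve with semigroup $H$. A large canonical ideal gives so many equations that the curve has to be rational.

To be precise, write $[x,y]$ for the set of integers between $x$ and $y$. For a set $A\subseteq[0,m-2]$ with $0\in A$, consider the numerical semigroup
$$H_A=\{0\}\cup(m+A)\cup[2m,\infty),$$
which has $F=2m-1$. For an integer $N\ge0$ put
$$A_N=\{a\in A\mid a\le N,\ a\ne N+1-m\}.$$

\begin{definition}\label{stiff}
A function $\delta:A\to k$ is \emph{$N$-additive} if $\sum_i\delta(a_i)=\sum_j\delta(b_j)$ for any two finite families $\{a_i\}$, $\{b_j\}$ in $A$ such that
$$\sum_i(m+a_i)=\sum_j(m+b_j)=d\quad\text{and}\quad 2m+N-d\in\calK.$$
We say that $H_A$ is \emph{stiff} over $k$ if the following conditions hold.
\begin{enumerate}[{\rm (1)}]
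\item $[0,m-1]\subseteq A+A$.
\item For every $N\ge0$ and every $N$-additive $\delta$, there are $\lambda,\mu\in k$, with $\mu=0$ if $N\ge m$, such that $\delta(a)=\lambda(m+a)+\mu$ for all $a\in A_N$.
\end{enumerate}
\end{definition}

For a nonzero Laurent series $f\in k((s))$ we write $\deg f=-\operatorname{ord}_sf$. We call $f$ monic if the coefficient of $s^{-\deg f}$ is $1$. Theorem \ref{main} rests on the next two results.

\begin{thm}\label{structure}
Suppose that $H_A$ is stiff over $k$. Let $\calO\subseteq k((s))$ be a $k$-subalgebra whose nonzero elements have exactly the degrees in $H_A$. Then there are $z\in k((s))$ of degree $1$ and monic polynomials $p,g_a\in k[z]$ of degrees $m$ and $a$, for $a\in A$, such that
$$\calO=k+\sum_{a\in A}k\,pg_a+p^2k[z].$$
\end{thm}

Let $\calH(m,n,L)$ be the set of the semigroups $H_A$ with
$$\sharp A=n,\qquad [0,L]\subseteq A,\qquad A\cap[m-1-L,m-1]=\emptyset.$$

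\begin{thm}\label{random}
For all $0<\eta<1/2$ and $\varepsilon>0$ there are integers $L$ and $m_0$ with the following property. If $m\ge m_0$ and $\eta m\le n\le(1-\eta)m$, then a proportion at least $1-\varepsilon$ of the members of $\calH(m,n,L)$ are stiff over every field.
\end{thm}

Several ingredients have earlier sources. Rings of the shape in Theorem \ref{structure} go back to D. Mumford \cite{M}, who showed by a dimension count that a general ring of this kind can be non-smoothable. That argument does not apply to individual monomial curves. The equations in Definition \ref{stiff} are those in Buchweitz's formula \cite{B2} for the first-order deformations of a monomial curve. The link between deformations and Weierstrass points is due to H. Pinkham \cite{P}. See J. Stevens \cite{S} for a recent study of non-smoothable curves, including examples whose deformations are all equisingular. Our way of solving the equations, by comparing two differences with a third one, resembles linearity testing \cite{BLR}.

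The paper is arranged as follows. Section 2 describes the canonical ideal of $k[[H_A]]$. Theorem \ref{structure} is proved in Section 3. In Section 4 we give conditions on $A$ and $\calK$ which imply stiffness. In Section 5 we show that they usually hold, and we count by genus. Section 6 treats smoothability and contains two examples.

\section{Preliminaries}

This section records the facts on canonical ideals and on Laurent series that lie behind the later arguments.

\begin{setting}\label{set}
Let $k$ be a field, $m\ge3$, and $0\in A\subseteq[0,m-2]$. We put $H=H_A$ and $n=\sharp A$, so that $F=2m-1$ and $g=2m-1-n$. Let $R=k[[H]]\subseteq V=k[[t]]$, with maximal ideal $\fkm$. Let $K=\sum_{x\in\calK}Rt^x$ be the fractional canonical ideal of $R$ (see \cite[Section 6]{CGKM}), and set $S=R[K]$ and $\fkc=R:S$.
\end{setting}

\begin{lemma}\label{K}
The following assertions hold.
\begin{enumerate}[{\rm (1)}]
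\item $\calK=\mathbb N\setminus\bigl((m-1-A)\cup\{2m-1\}\bigr)$.
\item For integers $d$ and $N$, we have $d-(N+1)\notin H$ if and only if $2m+N-d\in\calK$.
\item If $a,b\in A$ and $N-a-b\in\calK$, then $a,b\in A_N$.
\item If $[0,m-1]\subseteq A+A$, then $H$ is generated by $m+A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertions (1) and (2) follow from the definition of $\calK$, because $F=2m-1$.

(3) Since $\calK\subseteq\mathbb N$, we have $a,b\le N$. If $a=N+1-m$, then $N-a-b=m-1-b\notin\calK$ by (1). The same applies to $b$.

(4) The sums of two elements of $m+A$ cover $[2m,3m-1]$, and $m\in m+A$.
\end{proof}

The next proposition translates conditions on $\calK$ into the language of \cite{CGKM}. It explains the hypotheses of Section 4.

\begin{prop}\label{dual}
Suppose that $[0,m-1]\subseteq A+A$.
\begin{enumerate}[{\rm (1)}]
\item The set of exponents of $\fkm K$ is $m+A+\calK$, and $t^j\in R:\fkm$ if and only if $m-1-j\notin A+\calK$.
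\item We have $A+\calK\subseteq\mathbb N\setminus\{m-1\}$. Equality holds if and only if $R:\fkm\subseteq R+t^mV$.
\item If $1\in\calK$, then $S=V$, $\fkc=t^{2m}V$, and the Sally module of a canonical ideal of $R$ has rank $n+1$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Lemma \ref{K} (4), $\fkm$ is generated by the $t^{m+a}$. Moreover $j+m+a\in H$ if and only if $m-1-j-a\notin\calK$. This is the monomial form of the duality $R:\fkm=K:\fkm K$.

(2) Apply (1) to $j=0$ and to the nonzero integers $j\le m-1$.

(3) We have $t\in K$, so $S=V$ and $\fkc=t^{F+1}V$. The rank equals $\ell_R(R/\fkc)$ by \cite[Section 2]{CGKM}, and this length is $n+1$.
\end{proof}

We put $\deg0=-\infty$. The \emph{coefficient in degree $j$} of a Laurent series means the coefficient of $s^{-j}$. We call a $k$-subalgebra $\calO\subseteq k((s))$ an \emph{$H$-algebra} if the degrees of its nonzero elements are exactly the elements of $H$.

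\begin{lemma}\label{basis}
Let $\calO$ be an $H$-algebra, and choose a monic $e_h\in\calO$ of degree $h$ for each $h\in H$. Then every $f\in\calO$ is a linear combination of the $e_h$ with $h\le\deg f$. In particular, if $\calO\subseteq\calO'$ are both $H$-algebras, then $\calO=\calO'$.
\end{lemma}

\begin{proof}
Subtract leading terms successively. The process stops, because no nonzero element of $\calO$ has negative degree.
\end{proof}

\section{Stiff semigroups and proof of Theorem \ref{structure}}

We keep Setting \ref{set} and assume that $[0,m-1]\subseteq A+A$. The plan is to approximate a given $H$-algebra by subrings of a polynomial ring, one Laurent coefficient at a time.

A \emph{model} consists of a monic $z\in k((s))$ of degree $1$ and monic polynomials $P$ and $G_a$ in one variable, of degrees $m$ and $a$, for $a\in A$. Given a model, we put
$$y_a=P(z)G_a(z),\qquad \calO'=k+\sum_{a\in A}k\,y_a+P(z)^2k[z].$$
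Since $y_ay_b$ lies in the ideal $P(z)^2k[z]$ of $k[z]$, the space $\calO'$ is a ring. It is an $H$-algebra.

\begin{prop}\label{error}
Let $\calO$ be an $H$-algebra, and let $f_a\in\calO$ be monic of degree $m+a$ for each $a\in A$. Let $\nu\ge1$, and suppose that a model satisfies
\begin{equation}\label{approx}
\deg(f_a-y_a)\le m+a-\nu\quad\text{for all }a\in A.
\end{equation}
Let $\delta(a)$ be the coefficient of $f_a-y_a$ in degree $m+a-\nu$. Then $\delta$ is $(\nu-1)$-additive.
\end{prop}

\begin{proof}
Give the variable $X_a$ the weight $m+a$. For a monomial $M=\prod_iX_{a_i}$ of weight $d$, put $\delta(M)=\sum_i\delta(a_i)$. The $f_a$ and the $y_a$ are monic. Hence $M(f)-M(y)$ has degree at most $d-\nu$, and its coefficient in that degree is $\delta(M)$.

Let $M_1$ and $M_2$ be monomials of weight $d$ with $2m+(\nu-1)-d\in\calK$. The element $M_1(f)-M_2(f)\in\calO$ has degree less than $d$. By Lemmas \ref{K} (4) and \ref{basis}, it equals $\Psi(f)$ for a polynomial $\Psi$ all of whose monomials have weight less than $d$. Put $\Phi=M_1-M_2-\Psi$, so that $\Phi(f)=0$. Then
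$$-\Phi(y)=\Phi(f)-\Phi(y)$$
has degree at most $d-\nu$, and its coefficient in that degree is $\delta(M_1)-\delta(M_2)$. But $\Phi(y)$ belongs to the $H$-algebra $\calO'$, while $d-\nu\notin H$ by Lemma \ref{K} (2). Therefore $\delta(M_1)=\delta(M_2)$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{structure}$]
We construct, for each $\nu\ge1$, elements $f_a\in\calO$ and a model satisfying \eqref{approx}. For $\nu=1$, take any monic $f_a\in\calO$ of degree $m+a$, together with $z=s^{-1}$, $P(X)=X^m$, and $G_a(X)=X^a$.

Suppose that \eqref{approx} holds for $\nu$. Put $N=\nu-1$, and let $\delta$ be as in Proposition \ref{error}. Since $H$ is stiff, there are $\lambda,\mu\in k$, with $\mu=0$ if $\nu>m$, such that
$$\rho(a):=\delta(a)-\lambda(m+a)-\mu$$
vanishes on $A_N$. Thus $\rho(a)\ne0$ only if $a\ge\nu$ or $m+a=\nu$. We make the following replacements:
\begin{alignat*}{2}
z&\longmapsto z+\lambda z^{1-\nu},&&\\
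P&\longmapsto P+\mu X^{m-\nu}&\qquad&\text{if }\nu\le m,\\
G_a&\longmapsto G_a+\rho(a)X^{a-\nu}&&\text{if }\nu\le a,\\
f_a&\longmapsto f_a-\rho(a)&&\text{if }\nu=m+a.
\end{alignat*}
We again have a model, and the new $f_a$ lie in $\calO$ and are monic of degree $m+a$. Each replacement changes $f_a-y_a$ by a series of degree at most $m+a-\nu$. The first two lower its coefficient in that degree by $\lambda(m+a)$ and by $\mu$. The last two lower it by $\rho(a)$. Hence \eqref{approx} now holds for $\nu+1$.

The polynomials $P$, $G_a$ and the elements $f_a$ do not change once $\nu\ge2m$. The series $z$ converges $s$-adically to a monic series of degree $1$. In the limit we obtain a model with $f_a=y_a$ for all $a\in A$. The $f_a$ generate $\calO$ by Lemmas \ref{K} (4) and \ref{basis}, so $\calO\subseteq\calO'$. By Lemma \ref{basis} the two rings are equal.
\end{proof}

\begin{corollary}\label{nonW}
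If $H$ is stiff over $k$, then $H$ is not Weierstrass over $k$.
\end{corollary}

\begin{proof}
Suppose that $(C,P)$ realizes $H$. Expansion in a local parameter $s$ at $P$ identifies the coordinate ring $\calO$ of $C\setminus\{P\}$ with an $H$-algebra, and $\calO$ is integrally closed. By Theorem \ref{structure}, $p^2k[z]\subseteq\calO\subseteq k[z]$. Hence $z$ lies in the fraction field of $\calO$, and it is integral over $k[p^2]\subseteq\calO$. Therefore $z\in\calO$, which is impossible because $1\notin H$.
\end{proof}

\section{Dispersed semigroups}

In this section we reduce stiffness to the occurrence of a few short patterns in $A$ and $\calK$. We keep Setting \ref{set}. For $N\ge0$ we put
$$r(N)=\frac{\min\{N,m\}}{10},\qquad D_N=[0,2r(N)]\setminus\{N+1-m\}.$$

\begin{definition}\label{disp}
Let $L\ge100$ be an integer and suppose that $m\ge10L$. We say that $H$ is \emph{$L$-dispersed} if $[0,L]\subseteq A\cap\calK$ and the following conditions hold. All variables denote integers.
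\begin{enumerate}[{\rm (D1)}]
\item If $L/10\le a\le m-1$ and $0\le b\le a/2$, there is $c$ with $b<c<(a+b)/2$ such that $c\in A$ and $a+b-c\in A$.
\item If $x>L$ and $x\ne m-1$, there is $b\in[0,r(x)/2]$ such that $b\in A$ and $x-b\in\calK$.
\item If $N>L$, $1\le j\le r(N)$, and $a,a+j,a',a'+j\in D_N$, there is $b\in[0,r(N)]$ such that
$$b,\ b+j\in A\quad\text{and}\quad N-a-j-b,\ N-a'-j-b\in\calK.$$
\item If $N>L$ and $1\le j\le r(N)$, there is $b\in[0,r(N)-1]$ such that $b,\ b+j,\ b+j+1\in A\cap D_N$.
\end{enumerate}
\end{definition}

By Proposition \ref{dual}, Condition (D2) is a quantitative form of the statement that $\fkm K$ is as large as possible.

\begin{thm}\label{crit}
An $L$-dispersed semigroup is stiff over every field.
\end{thm}

\begin{proof}
We first note that
\begin{equation}\label{sum}
[0,4m/3]\subseteq A+A.
\end{equation}
Indeed, $\sigma\le L$ is the sum $0+\sigma$. For $L<\sigma\le m-1$, use (D1) with $(a,b)=(\sigma,0)$. For $m\le\sigma\le4m/3$, use it with $(a,b)=(m-1,\sigma-m+1)$. In particular, Condition (1) of Definition \ref{stiff} holds.

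Let $\delta$ be $N$-additive. Then, for $a,b,c,d\in A$,
\begin{equation}\label{quad}
\delta(a)+\delta(b)=\delta(c)+\delta(d)\quad\text{if }a+b=c+d\in N-\calK.
\end{equation}

Suppose that $N\le L$. Then $A_N=[0,N]\subseteq\calK$, and \eqref{quad} gives $\delta(a+1)-\delta(a)=\delta(1)-\delta(0)$ for $0\le a<N$. So $\delta$ has the required form on $A_N$. From now on we assume that $N>L$, and we write $r=r(N)$.

\begin{claim}\label{c1}
There are $\lambda,\mu'\in k$ such that $\delta(a)=\lambda a+\mu'$ for all $a\in A_N$ with $a\le r$.
\end{claim}

\begin{proof}[Proof of Claim $\ref{c1}$]
Let $1\le j\le r$, and suppose that $a,a+j,a',a'+j\in A\cap D_N$. Take $b$ as in (D3). Applying \eqref{quad} to $(a+j)+b=a+(b+j)$, and likewise for $a'$, we obtain
$$\delta(a+j)-\delta(a)=\delta(b+j)-\delta(b)=\delta(a'+j)-\delta(a').$$
Thus $\lambda_j=\delta(a+j)-\delta(a)$ does not depend on the pair $a,a+j\in A\cap D_N$. Such a pair exists by (D4). If $j+1\le r$, the triple in (D4) gives $\lambda_{j+1}=\lambda_j+\lambda_1$. Hence $\lambda_j=j\lambda_1$ for $1\le j\le r$. The elements of $A_N\cap[0,r]$ lie in $D_N$ and differ by at most $r$. The claim follows with $\lambda=\lambda_1$.
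\end{proof}

\begin{claim}\label{c2}
We have $\delta(a)=\lambda a+\mu'$ for all $a\in A_N$.
\end{claim}

\begin{proof}[Proof of Claim $\ref{c2}$]
We use induction on $a$, and may assume that $a>r$. Then $a>L/10$. Put $x=N-a$. Since $a\in A_N$, we have $x\ge0$ and $x\ne m-1$. If $x\le L$, let $b=0$. Otherwise take $b$ as in (D2). In both cases
$$b\in A,\qquad N-a-b\in\calK,\qquad b\le r/2<a/2.$$
By (D1) there are $c,d\in A$, both less than $a$, with $c+d=a+b$. Lemma \ref{K} (3) shows that $b,c,d\in A_N$. By \eqref{quad} and the induction hypothesis,
$$\delta(a)=\delta(c)+\delta(d)-\delta(b)=\lambda a+\mu'.\qedhere$$
\end{proof}

It remains to show that $\mu'=\lambda m$ when $N\ge m$. We first find an integer
$$\sigma\in[m,4m/3]\quad\text{with}\quad N-\sigma\in\calK.$$
If $N\le4m/3$, take $\sigma=N$. Otherwise choose $x\in\{N-m,N-m-1\}$ different from $m-1$. Then $x>L$, so (D2) gives $b\le m/20$ with $x-b\in\calK$. We take $\sigma=N-x+b$, which lies in $[m,\,m+1+m/20]$.

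By \eqref{sum} we can write $\sigma=a_1+a_2$ and $\sigma-m=b_1+b_2$ with $a_i,b_i\in A$. Then
$$(m+a_1)+(m+a_2)=2m+\sigma=(m+b_1)+(m+b_2)+(m+0).$$
Since $\delta$ is $N$-additive, $\delta(a_1)+\delta(a_2)=\delta(b_1)+\delta(b_2)+\delta(0)$. Here $a_1,a_2\in A_N$ by Lemma \ref{K} (3). Also $b_1,b_2,0\in A_N$, because they are at most $\sigma-m\le N-m$. Claim \ref{c2} now gives
$$\lambda\sigma+2\mu'=\lambda(\sigma-m)+3\mu',$$
that is, $\mu'=\lambda m$.
\end{proof}

\section{The number of stiff semigroups}

We now prove Theorem \ref{random} and Assertion (1) of Theorem \ref{main}. By Lemma \ref{K} (1), every member of $\calH(m,n,L)$ satisfies $[0,L]\subseteq A\cap\calK$.

\begin{proof}[Proof of Theorem $\ref{random}$]
Put $\theta=\eta^5/12800$, and choose $L\ge100$ so that
\begin{equation}\label{tail}
\sum_{u\ge L/10}12u^4e^{-\theta u}<\varepsilon.
\end{equation}
Let $m$ be large in terms of $L$ and $\eta$, and choose $H\in\calH(m,n,L)$ uniformly at random. Thus $A\cap Z$ is a uniformly random subset with $n-L-1$ elements of
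$$Z=[L+1,m-L-2].$$
By Theorem \ref{crit}, it suffices to show that (D1)--(D4) hold with probability at least $1-\varepsilon$.

By a \emph{requirement} we mean one instance of (D1)--(D4), with all its given integers fixed. Its \emph{parameter} is $a$ in (D1), $x$ in (D2), and $N$ in (D3) and (D4). Its \emph{size} $u$ is the minimum of the parameter and $m$, so that $u\ge L/10$. Its \emph{candidates} are the values of $c$ in (D1), or of $b$ in (D2)--(D4), in the stated range. Each requirement has at least $u/20$ candidates.

If the parameter is at least $3m$, all the conditions involving $\calK$ hold automatically, and $D_N=[0,m/5]$. Such a requirement is therefore equivalent to one with parameter $3m$, and we need only consider parameters at most $3m$. There are then at most $12u^4$ requirements of size $u$.

\begin{claim}\label{c3}
A requirement of size $u$ fails with probability at most $e^{-\theta u}$.
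\end{claim}

\begin{proof}[Proof of Claim $\ref{c3}$]
By Lemma \ref{K} (1), the condition $\kappa\in\calK$ means $m-1-\kappa\notin A$ when $0\le\kappa\le m-1$. It is automatic when $\kappa\ge m$ and $\kappa\ne2m-1$. So a candidate prescribes, for at most four positions, whether they belong to $A$.

These prescriptions do not contradict one another. In (D2), the positions $b$ and $m-1-x+b$ differ because $x\ne m-1$. In (D3), the position $m-1-N+a+j+b$ equals $b$ only if $a+j=N+1-m$, and it equals $b+j$ only if $a=N+1-m$. Both cases are excluded by the definition of $D_N$, and the same holds for $a'$. Conditions (D1) and (D4) only ask for membership in $A$.

Call a candidate \emph{unusable} in any of the following cases:
\begin{enumerate}[{\rm (i)}]
\item it asks an element of $[m-1-L,m-1]$ to lie in $A$;
\item it asks an element of $[m-1-L,m-1]\cup\{2m-1\}$ to lie in $\calK$;
\item it belongs to (D4), and one of $b,b+j,b+j+1$ equals $N+1-m$.
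\end{enumerate}
All the integers which a candidate asks to lie in $A$ or $\calK$ are between $0$ and the parameter. Hence every candidate is usable if the parameter is less than $m-1-L$. Otherwise $u\ge m-1-L$, and at most $4L+11$ candidates are unusable. As $m$ is large, there are always at least $u/50$ usable candidates.

A usable candidate succeeds as soon as its prescriptions inside $Z$ hold. Call the set of these positions its \emph{block}. Each of the at most four positions is an injective function of the candidate, so a block meets the blocks of at most $15$ other candidates. We can therefore select at least $u/800$ usable candidates with pairwise disjoint blocks. We keep $q=\lceil\eta u/800\rceil$ of them.

Reveal the positions in these blocks one after another. At most $4q\le\eta m/200+4$ positions are revealed in all. At each step, the unrevealed part of $Z$ contains at least $\eta m/2$ elements of $A$ and at least $\eta m/2$ non-elements. So each prescription holds with conditional probability at least $\eta/2$, whatever has been revealed before. The probability that all $q$ candidates fail is at most
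$$\bigl(1-(\eta/2)^4\bigr)^q\le e^{-\theta u}.\qedhere$$
\end{proof}

Summing over all requirements and using \eqref{tail} completes the proof.
\end{proof}

The passage to a fixed genus uses the Fibonacci count of the semigroups with $F<2m$, which is due to Y. Zhao \cite{Zh}.

\begin{thm}\label{count}
There is $c>0$ such that, for all large $g$, at least $c\,n_g$ numerical semigroups of genus $g$ are stiff over every field.
\end{thm}

\begin{proof}
Take $L$ and $m_0$ from Theorem \ref{random} with $\eta=1/10$ and $\varepsilon=1/2$. Encode $H_A$ by the word of length $m$ whose letter in position $a\in[0,m-1]$ is $1$ if $a\in A$ and $2$ otherwise. The letters add up to $2m-n=g+1$. In particular, $(g+1)/2\le m\le g+1$.

Let $\calH_g$ be the union of the sets $\calH(m,n,L)$ with $2m-1-n=g$. Its members correspond to the words with sum $g+1$ which begin with $L+1$ ones and end with $L+1$ twos. The number $w_i$ of words with sum $i$ satisfies $w_0=w_1=1$ and $w_i=w_{i-1}+w_{i-2}$, so that $w_i\ge\varphi^{i-1}$. Hence
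$$\sharp\calH_g=w_{g-3L-2}\ge\varphi^{g-3L-3}.$$

If $n<m/10$ or $n>9m/10$, then one letter occurs fewer than $(g+1)/10$ times. A word is determined by its length and the positions of that letter. By the entropy bound for binomial sums, the number of such words is at most
$$2(g+1)\sum_{i\le(g+1)/10}\binom{g+1}{i}\le2(g+1)(1.39)^{g+1}=o(\varphi^g).$$
For large $g$, Theorem \ref{random} applies to all the remaining pairs $(m,n)$. So at least $(\frac12-o(1))\varphi^{g-3L-3}$ members of $\calH_g$ are stiff over every field. Since $n_g=O(\varphi^g)$ by \cite{Z}, the assertion follows.
\end{proof}

Theorem \ref{count} and Corollary \ref{nonW} prove Assertion (1) of Theorem \ref{main}.

\section{Deformations of semigroup rings}

Stiffness also controls deformations of arbitrary weight. Together with Theorem \ref{count}, the following result completes the proof of Theorem \ref{main}.

\begin{thm}\label{smooth}
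Let $k$ be algebraically closed of characteristic zero. If $H$ is stiff over $k$, then $k[[H]]$ is not smoothable.
\end{thm}

\begin{proof}
The origin is the only singular point of $R_0=k[z^h\mid h\in H]$, so we may work with $R_0$. Put $Q=k[z,z^{-1}]$. Since $Q$ is a smooth localization of $R_0$, the space $T^1$ of first-order deformations of $R_0$ fits into an exact sequence
$$\Der_k(R_0,Q)\to\Der_k(R_0,Q/R_0)\to T^1\to0$$
(see \cite[Section 1]{S}). A derivation into $Q/R_0$ gives the deformation of $R_0$ as a subring of $Q[\epsilon]/(\epsilon^2)$.

Let $B$ be the polynomial ring over $k$ in variables $u_i$ and $v_{aj}$, where $i\in[0,m-1]$, $a\in A$, and $j\in[0,m-1]\setminus A$. Put
$$P=z^m+\sum_iu_iz^i,\qquad G_a=z^a+\sum_jv_{aj}z^j,\qquad I=\sum_{a\in A}B\,PG_a+P^2B[z].$$
The subring $\mathcal A=B\oplus I$ of $B[z]$ has a free complement as a $B$-module. This complement has a basis consisting of the $z^i$ with $1\le i<m$ and the $Pz^j$ with $j\in[0,m-1]\setminus A$. Hence $\mathcal A$ is a flat deformation of $R_0$.

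The ideal $I$ defines a section. Since $I^2\subseteq P^2B[z]$, the module $I/I^2$ has a free quotient of rank $n$, and $n\ge2$ because $0,1\in A$. So every deformation induced from $\mathcal A$ is singular along a section.

It remains to show that $\mathcal A$ is versal. As $B$ is smooth, it suffices to show that the Kodaira--Spencer map onto $T^1$ is surjective. The tangent vector $\partial/\partial u_i$ gives the derivation $z^{m+a}\mapsto z^{i+a}$. The vectors $\partial/\partial v_{aj}$ span all the derivations which send each generator $z^{m+a}$ into $(z^mk[z]+R_0)/R_0$.

Let $\xi\in\Der_k(R_0,Q/R_0)$ be homogeneous of degree $-\nu$, and write
$$\xi(z^{m+a})=\delta(a)z^{m+a-\nu}\bmod R_0.$$
If $\nu\le0$, then $\xi$ is in the span of the $\partial/\partial v_{aj}$. If $\nu\ge1$, the Leibniz rule and Lemma \ref{K} (2) show that $\delta$ is $(\nu-1)$-additive. Take $\lambda$ and $\mu$ as in Definition \ref{stiff}. Subtract from $\xi$ the trivial class $\lambda z^{1-\nu}d/dz$ and, if $\nu\le m$, the class of $\mu\,\partial/\partial u_{m-\nu}$. The new $\delta(a)$ vanishes unless $a\ge\nu$ or $m+a=\nu$. So what remains of $\xi$ is in the span of the $\partial/\partial v_{aj}$.
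\end{proof}

We end with two examples which show the limits of the method. The first shows that the conditions at the two ends of $A$ do not by themselves imply stiffness.

\begin{ex}
Let $A=[0,b]$ with $m/2\le b\le m-2$, and let $N=m+b-1$. If $N-\sigma\in\calK$, then $\sigma\le b-1$ or $2b+1\le\sigma\le m+b-1$. In either case all the factorizations of $2m+\sigma$ have the same length. Hence the constant function $1$ is $N$-additive. It is not a multiple of $m+a$ on $A_N=[0,b-1]$, so $H_A$ is not stiff.
\end{ex}

The second example concerns the semigroups which contain $2m-1$.

\begin{ex}\label{elliptic}
Let $k$ be algebraically closed, and let $A\subseteq[0,m-1]$ contain $0$ and $m-1$. Take a point $P$ on an elliptic curve $E$. Choose an effective divisor $D$ of degree $m-1$ on $E\setminus\{P\}$ such that $2D$ is not linearly equivalent to $(2m-2)P$. Let $\mathfrak d$ be the ideal of $D$ in the coordinate ring of $E\setminus\{P\}$.

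By the Riemann--Roch theorem, the pole orders of $\mathfrak d$ are the integers $\ge m$, and those of $\mathfrak d^2$ are the integers $\ge2m-1$. Choose $f_a\in\mathfrak d$ with pole order $m+a$ for each $a\in A\setminus\{m-1\}$. Then $k+\sum_akf_a+\mathfrak d^2$ is a ring with set of pole orders $\{0\}\cup(m+A)\cup[2m,\infty)$, and its fraction field is $k(E)$.

So the conclusion of Theorem \ref{structure} fails for all these semigroups. By the count of words in Section 5, they also form a positive proportion. A proof that the Weierstrass semigroups have density zero will therefore have to allow singular curves whose normalization has positive genus.
\end{ex}

\end{document}
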